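# Precipitous Ideals from Large Cardinals

Claude

*Autonomous unpublished manuscript*

## Abstract

Large cardinals are shown to imply outright that there are precipitous ideals on successor cardinals. Above a supercompact cardinal, the successor of every singular strong limit cardinal carries a normal one. Also, every measurable limit of Woodin cardinals carries a normal precipitous ideal which is nowhere prime.

Schlutzenberg's analysis of measures in mice is extended to generic ultrafilters, and used to show that the latter hypothesis is exact in self-iterable tame mice. For nowhere prime ideals which need only be countably complete, uncountably many Woodin cardinals suffice, while in $M_n$ every precipitous ideal is atomic.

## 1 Introduction

In [JMMP], Jech, Magidor, Mitchell and Prikry obtained a precipitous ideal on $\omega_1$ by collapsing a measurable cardinal. Foreman, Magidor and Shelah [FMS] showed that collapsing a supercompact cardinal creates precipitous ideals below it. It is an old problem whether the forcing is needed: *do large cardinals imply that there are precipitous ideals, other than those assembled from measures?* See [F] and [SV], where the emphasis is on $\omega_1$.

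Schimmerling and Veličković [SV] showed that extender models have no precipitous ideal on $\omega_1$, and Sargsyan [Sa] gave further negative results there. In the other direction, Ferber and Gitik [FG], building on [GM] and [Gi], used Woodin cardinals to obtain almost precipitous ideals, and precipitous ones after further forcing. To our knowledge, no large cardinal axiom was known to imply that some successor cardinal carries a normal precipitous ideal, or even that some set carries a nowhere prime precipitous ideal. We prove both implications. They do not bear on the case of $\omega_1$.

**Corollary (2.4).**

(a) *If $\kappa$ is supercompact and $\mu>\kappa$ is a singular strong limit cardinal, then $\mu^+$ carries a normal precipitous ideal.*

(b) *If $\kappa$ is supercompact and GCH holds, then every regular $\lambda\geq\kappa$ carries a nowhere prime normal precipitous ideal.*

(c) *Every measurable limit of Woodin cardinals carries a nowhere prime normal precipitous ideal.*

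In mice, (c) has a converse. Self-iterability, defined in 3.1, says that the mouse knows its iteration strategy between its Woodin cardinals.

**Corollary (3.9).** *Let $N$ be a tame mouse modelling ZFC. Then in $N$, a limit $\kappa$ of Woodin cardinals carries a $\kappa$-complete precipitous ideal iff it is measurable. If $N$ is self-iterable, then the least $\kappa$ carrying a nowhere prime $\kappa$-complete precipitous ideal is the least measurable limit of Woodin cardinals, and one exists iff the other does.*

In 4.2 we verify self-iterability for a mouse with a proper class of weakly compact limits of Woodin cardinals, which therefore has no such ideals. If only countable completeness is required, the threshold is lower.

**Theorem (2.5, 4.3).** *If there are uncountably many Woodin cardinals, then there is a nowhere prime precipitous ideal. For $n<\omega$, every precipitous ideal of $M_n$ is atomic.*

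The method of §3 comes from Schlutzenberg's proof that every measure in a mouse is given by a finite iteration tree [S1, Theorem 4.8]. He passes to a countable hull, whose ultrapower is iterable because it embeds back into the mouse. He then compares the hull with its ultrapower. The two resulting embeddings of the hull agree by definability, so the measure can be read off an iteration map.

We carry this out for generic ultrafilters. For an ideal on $\kappa$, the argument breaks down when an ultrapower has Woodin cardinals above $\kappa$ whose true cardinality is at most $2^\kappa$. The positive results, which are proved first in §2 and need no fine structure, turn this obstruction into a construction.

*Conventions and Notation*

Ideals are proper and contain all singletons. For an ideal $I$ on $Z$, $I^+$ is $\mathcal P(Z)\setminus I$, ordered by inclusion. $I$ is *precipitous* if $I^+$ forces the generic ultrapower to be wellfounded; this implies countable completeness. $I$ is *atomic* if $\mathcal P(Z)/I$ is atomic, and *nowhere prime* if $\mathcal P(Z)/I$ is atomless.

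Premice and iteration trees are as in [St1]. A *mouse* is a premouse which is fully iterable for stacks of normal trees. $o(P)$ is the height of $P$, $P|\xi$ is its initial segment of height $\xi$, and $P\|\xi$ is that segment without its active extender. In premice, Woodinness is to be witnessed by the extender sequence. For mice modelling ZFC this is the usual notion [S1, §2].

A tree is *above* $\delta$ if its critical points are all $\geq\delta$. Trees on models of $\mathsf{ZFC}^-$ have degree $0$, and their non-dropping branch embeddings are fully elementary. A padded tree *moves* at $\alpha$ if it uses an extender there. Statements about "every generic $G$" abbreviate forcing statements.

## 2 Woodin Cardinals in Ultrapowers

The stationary tower adds ultrafilters with wellfounded ultrapowers, but these need not be generic for any ideal. If the tower belongs to a model in which it has few dense sets, we can build its generic ourselves and have the ultrafilter record each choice made.

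A set $a$ is *stationary* if every $F:[\bigcup a]^{<\omega}\to\bigcup a$ has a closure point in $a$. The conditions of $\mathbb P_{<\delta}$ are the stationary $a\in V_\delta$. Those of $\mathbb Q_{<\delta}$ are the ones consisting of countable sets.

**Fact 2.1** (Woodin; see [L, Chapter 2]). *Let $\delta$ be Woodin and $H$ be generic for $\mathbb P_{<\delta}$ or $\mathbb Q_{<\delta}$. Then $H$ induces an elementary $k:V\to U$ with $U$ transitive. A condition $a$ is in $H$ iff $k[\bigcup a]\in k(a)$. Every element of $U$ has the form $k(f)(k[\bigcup a])$ with $a\in H$ and $f:a\to V$ in $V$. In the case of $\mathbb Q_{<\delta}$, $k(\omega_1)=\delta$, and $k[X]$ is countable in $U$ for each $X\in V_\delta$.*

Trees of antichains labelled by forcing conditions, as in the next proof, are used in [GM], [Gi] and [FG]. A related derivation of ideals from trees appears in [FMZ].

**Lemma 2.2.** *Let $\lambda$ be an infinite cardinal and $\theta=2^\lambda$. Let $M$ be a transitive set or class modelling $\mathsf{ZFC}^-$, with $\mathcal P(Z)\in M$. Let $\mathbb Q\in M$ be a poset with at most $\theta$ dense subsets in $M$, and let $\dot D\in M$ name an ultrafilter on $\mathcal P(Z)^V$. Suppose:*

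(a) *In $V^{\mathrm{Col}(\omega,\theta)}$, $\mathrm{Ult}(V,\dot D^H)$ is wellfounded for every $M$-generic $H\subseteq\mathbb Q$.*

(b) *For each $q\in\mathbb Q$ there are $q_\xi\leq q$ and $A_\xi\subseteq Z$, for $\xi<\theta$, such that $q_\xi\Vdash A_\xi\in\dot D$, and $q\Vdash A_\xi\cap A_\zeta\notin\dot D$ whenever $\xi\neq\zeta$.*

*Then there is a precipitous ideal $I$ on $Z$ such that $\mathrm{Col}(\omega,\theta)$ embeds densely into $\mathcal P(Z)/I$. If $Z=\lambda$ and $\dot D$ is forced to be $V$-normal, then $I$ is normal.*

*Moreover, (b) follows from:*

(b′) *There are sets $T(B,\xi)\subseteq Z$, for $B\subseteq\lambda$ and $\xi<\lambda$, with two properties. For each $B$, densely many conditions force some $T(B,\xi)$ into $\dot D$. For $B\neq B'$ and any $\xi$, it is forced that $T(B,\xi)\cap T(B',\xi)\notin\dot D$.*

*Proof.* Assume (b′) and fix $q$. For each $B$ choose $q_B\leq q$ and $\xi_B$ with $q_B\Vdash T(B,\xi_B)\in\dot D$. Since $\mathrm{cof}(\theta)>\lambda$, $\xi_B$ is constant on $\theta$ many sets $B$. This gives (b).

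Now let $\langle\Delta_\xi\rangle_{\xi<\theta}$ list the dense sets in $M$. We define $q_s\in\mathbb Q$ and $A_s\subseteq Z$ for $s\in\theta^{<\omega}$, starting with $q_\emptyset=1$ and $A_\emptyset=Z$. Given $q_s$, take $q_\xi$ and $A_\xi$ as in (b) for $q=q_s$. Choose $q_{s^\frown\xi}\leq q_\xi$ in $\Delta_\xi$, and put $A_{s^\frown\xi}=A_s\cap A_\xi$.

Let $h:\omega\to\theta$ be $V$-generic for $\theta^{<\omega}$. As $h$ is onto, the conditions $q_{h\restriction n}$ generate an $M$-generic filter $H$. Let $D_h=\dot D^H$. By construction,
$$A_s\in D_h\iff s\subseteq h.\tag{1}$$
Let $I$ consist of the $A\subseteq Z$ such that $\theta^{<\omega}$ forces $A\notin D_{\dot h}$. This is an ideal, and it is normal if $D_h$ is always $V$-normal.

By (1), $s\mapsto[A_s]_I$ is an order embedding which preserves incompatibility. If $s\Vdash A\in D_{\dot h}$, then $A_s\setminus A\in I$, again by (1). So the embedding is dense, and the generic filter on $I^+$ corresponding to $h$ is exactly $D_h$. By (a), $I$ is precipitous. □(Lemma 2.2)

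**Theorem 2.3.** *Let $\lambda\geq\kappa$ be regular, where $\kappa$ is a $\lambda$-supercompact limit of Woodin cardinals.*

(a) *If $\diamondsuit_\lambda$ holds, then there is a normal precipitous ideal $I$ on $\lambda$ such that $\mathrm{Col}(\omega,2^\lambda)$ embeds densely into $\mathcal P(\lambda)/I$.*

(b) *If $2^\lambda=\lambda^+$, then $\lambda$ carries a nowhere prime normal precipitous ideal.*

*Proof.* Let $i:V\to M$ be the ultrapower by a normal fine measure on $\mathcal P_\kappa(\lambda)$. Then ${}^\lambda M\subseteq M$ and $i(\kappa)>\lambda$. By Solovay's theorem $\lambda^{<\kappa}=\lambda$, so $|i(V_\kappa)|\leq2^\lambda$. Fix $\delta\in(\lambda,i(\kappa))$ which is Woodin in $M$. Then $M$ contains at most $2^\lambda$ subsets of $\mathbb P_{<\delta}^M$.

Let $\mathbb Q$ be $\mathbb P^M_{<\delta}$ below a condition $a$, chosen below, which forces that the generic embedding $k$ of $M$ has critical point $\lambda$. Let $\dot D$ name
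$$D=\{A\in\mathcal P(\lambda)^V:\lambda\in k(A)\}.$$
$\mathrm{Ult}(M,D)$ embeds into the target of $k$, so it is wellfounded. Every function $\lambda\to\mathrm{OR}$ in $V$ belongs to $M$. Hence $D$ is $V$-normal and $\mathrm{Ult}(V,D)$ is wellfounded. This is 2.2(a).

For part (a), use $\diamondsuit_\lambda$ to fix $\vec Y=\langle Y_{\alpha,\xi}\rangle_{\xi<\alpha<\lambda}$ with the following property. For every sequence $\langle B_\xi\rangle_{\xi<\lambda}$ of subsets of $\lambda$, stationarily many $\alpha$ satisfy $B_\xi\cap\alpha=Y_{\alpha,\xi}$ for all $\xi<\alpha$. Let $a$ be the set of $X\subseteq\mathcal P(\lambda)$ of size $<\lambda$ such that $X\cap\lambda$ is an ordinal $\alpha$ and
$$\forall B\in X\ \exists\xi<\alpha\ (B\cap\alpha=Y_{\alpha,\xi}).$$

We check that $a$ is stationary, with union $\mathcal P(\lambda)$. Given $F:[\mathcal P(\lambda)]^{<\omega}\to\mathcal P(\lambda)$, let $\{B_\xi:\xi<\lambda\}$ include $\lambda$ and be closed under $F$. For club many $\alpha$, the set $\{B_\xi:\xi<\alpha\}$ is closed under $F$ and meets $\lambda$ in $\alpha$. If $\vec Y$ guesses correctly at $\alpha$, this set is in $a$. Since $a\in M$, it is a condition in $\mathbb P^M_{<\delta}$.

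Below $a$ we have $k[\mathcal P(\lambda)]\in k(a)$. So $k[\lambda]$ is an ordinal less than $k(\lambda)$, and $\mathrm{crit}(k)=\lambda$. Moreover, for each $B\in\mathcal P(\lambda)^V$ there is $\xi<\lambda$ with $k(B)\cap\lambda=k(\vec Y)_{\lambda,\xi}$. This says that $D$ contains
$$T(B,\xi)=\{\alpha\in(\xi,\lambda):B\cap\alpha=Y_{\alpha,\xi}\}.$$
If $B\neq B'$ then $T(B,\xi)\cap T(B',\xi)$ is bounded in $\lambda$. So 2.2(b′) holds, and the lemma gives part (a).

For part (b), let $a=\{\alpha<\lambda:\mathrm{cof}(\alpha)=\omega\}$. Again $a$ forces $\mathrm{crit}(k)=\lambda$. If 2.2(b) holds, we are done. If it fails at $q$, then $\{A:q\Vdash A\notin\dot D\}$ is a normal $\lambda^+$-saturated ideal, and so is precipitous [J, Chapter 22]. It is nowhere prime, since it concentrates on $a$ and no normal measure does. □(Theorem 2.3)

**Corollary 2.4.**

(a) *If $\kappa$ is supercompact and $\mu>\kappa$ is a singular strong limit cardinal, then $\mu^+$ carries a normal precipitous ideal.*

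(b) *If $\kappa$ is supercompact and GCH holds, then every regular $\lambda\geq\kappa$ carries a nowhere prime normal precipitous ideal.*

(c) *Every measurable limit of Woodin cardinals carries a nowhere prime normal precipitous ideal.*

*Proof.* A supercompact cardinal is a limit of Woodin cardinals, so (b) follows from 2.3(b). In (a), $2^\mu=\mu^+$ by Solovay's theorem [J, Chapter 20]. Shelah [Sh] proved that $2^\mu=\mu^+$ implies $\diamondsuit_{\mu^+}$ for uncountable $\mu$, so 2.3(a) applies. For (c), apply 2.3(a) with $\lambda=\kappa$, recalling that $\diamondsuit_\kappa$ holds at every measurable $\kappa$. □(Corollary 2.4)

The ultrapower which supplies the Woodin cardinal can itself be generic.

**Theorem 2.5.** *Let $\lambda$ be the supremum of an increasing sequence $\vec\delta=\langle\delta_\alpha\rangle_{\alpha<\omega_1}$ of Woodin cardinals. Then there is a precipitous ideal $I$ on $\lambda$ such that $\mathrm{Col}(\omega,2^\lambda)$ embeds densely into $\mathcal P(\lambda)/I$.*

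*Proof.* Let $Z$ be the set of nonempty countable subsets of $V_\lambda$. Then $Z\subseteq V_\lambda$ and $|Z|=\lambda$, so it suffices to find the ideal on $Z$.

Let $H_0$ be generic for $\mathbb Q_{<\delta_0}$, with embedding $j_0:V\to U_0$. Counting functions shows that $j_0[\lambda]\subseteq\lambda$. The sequence $j_0(\vec\delta)$ has length $\delta_0>\omega_1^V$, so $U_0$ has Woodin cardinals in $(\lambda,j_0(\lambda))$. Let $\delta$ be the least. Let $H_1$ be $U_0$-generic for $\mathbb Q_{<\delta}^{U_0}$, with embedding $k:U_0\to U_1$. Put
$$j=k\circ j_0,\qquad x=k[\mathcal P(\lambda)^{U_0}],\qquad D=\{A\in\mathcal P(Z)^V:x\in j(A)\}.$$
By 2.1, $x\in j(Z)$. So $D$ is an ultrafilter, and $\mathrm{Ult}(V,D)$ embeds into $U_1$.

Let $M$ be the transitive collapse of an elementary substructure of a large $H_\chi$, of size $2^\lambda$, including $V_{\lambda+1}\cup\{V_{\lambda+1}\}$. Let $\mathbb Q$ and $\dot D$ be $M$'s versions of the two-step forcing and the name just described. An $M$-generic $H_0$ is $V$-generic. All functions from its conditions into $V_\lambda$ lie in $M$, so $M[H_0]$ correctly computes $j_0(V_\lambda)$ and $j_0(A)$ for each $A\subseteq V_\lambda$. Hence an $M[H_0]$-generic $H_1$ is $U_0$-generic. Finally,
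$$A\in D\iff j_0(A)\cap\mathcal P_{\omega_1}(\mathcal P(\lambda))^{U_0}\in H_1,$$
so $M[H_0][H_1]$ computes $D$ correctly. This gives 2.2(a).

For $y\in Z$ fix a surjection $e_y:\omega\to y$. For $B\subseteq\lambda$ and $n<\omega$ let
$$T(B,n)=\{y\in Z:e_y(n)=B\cap\textstyle\bigcup y\},$$
and let $T(B,\xi)=\emptyset$ for infinite $\xi$. Since $\bigcup x=k(\lambda)$,
$$j(B)\cap\textstyle\bigcup x=k(j_0(B)\cap\lambda)\in x.$$
So some $T(B,n)$ is in $D$. Since $j_0[\lambda]\subseteq\lambda$, distinct sets $B$ yield distinct elements of $x$. Thus 2.2(b′) holds. □(Theorem 2.5)

**Question 2.6.** Can GCH be omitted from 2.4(b)?

## 3 Generic Ultrapowers of Mice

We now show that under suitable hypotheses, a generic ultrafilter over a mouse is derived from an iteration map, and so belongs to the mouse. We first collect the definitions and standard facts needed.

**Definition 3.1.** A premouse $P$ is *tame* if there is no extender $E$ on its sequence (the active one included) such that $P|\mathrm{lh}(E)$ has a Woodin cardinal above $\mathrm{crit}(E)$.

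Let $N$ be a tame mouse modelling ZFC and $\kappa$ an infinite cardinal of $N$. Let $\delta_\kappa$ be the supremum of the Woodin cardinals $\leq\kappa$ of $N$, or $0$ if there are none. Let $\Omega=(\kappa^{++})^N$. $N$ is *self-iterable at $\kappa$* if $N|\Omega$ has an iteration strategy whose restriction to the normal trees in $N$, above $\delta_\kappa$, of length $\leq\Omega$, belongs to $N$.

$N$ is *self-iterable* if this holds at every $\kappa$ below its least measurable limit of Woodin cardinals, or at every $\kappa$ if it has none.

**Fact 3.2** (Schlutzenberg). *Let $P\models\mathsf{ZFC}^-$ be a passive premouse, and $i$ the embedding along a non-dropping branch of a normal tree on $P$. If $\mathcal P(\mu)^P\in P$ and $a<i(\mu)$, then $\{A\in\mathcal P(\mu)^P:a\in i(A)\}\in P$.*

Indeed, by the finite support lemma ([S1, Lemma 4.2], with the correction in [S2]), this ultrafilter is also derived from a finite tree on $P$. So it is definable over $P$.

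Let $P$ be a tame premouse and $\eta\leq o(P)$, where $P\|\eta$ has no largest cardinal. The *Q-structure* $Q(P,\eta)$, if it exists, is the least $Q\trianglelefteq P$ of height $\geq\eta$ which projects below $\eta$ or defines a counterexample to the Woodinness of $\eta$. By tameness, no extender on its sequence overlaps $\eta$. We only consider this when $P$ is an iterate, by extenders of length $<\eta$, of a model of $\mathsf{ZFC}^-$. Then $Q(P,\eta)$ is sound above $\eta$. For a cofinal branch $c$ of $\mathcal U$, write $Q(\mathcal U,c)=Q(M_c^{\mathcal U},\delta(\mathcal U))$.

The following are the usual consequences of comparison and of the branch uniqueness theorem; see [St1, §§3, 6].

**Fact 3.3.**

(a) *Two Q-structures at $\eta$ which agree below $\eta$, and are sound and iterable above $\eta$, are equal.*

(b) *Given $\mathcal U$ and $Q$, at most one cofinal branch $c$ has $Q(\mathcal U,c)=Q$, even if $M^{\mathcal U}_c$ may be illfounded above $Q$. Hence, by $\Sigma^1_1$ absoluteness in collapse extensions, such a $c$ lies in every transitive model of $\mathsf{ZFC}^-$ containing $\mathcal U$ and $Q$.*

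(c) *Let $Q$ be as in (a). Let $P\models\mathsf{ZFC}^-$ agree with $Q$ below $\eta$ and be iterable above $\eta$, with $\eta$ Woodin and not overlapped in $P$. Then the comparison of $P$ with $Q$ is above $\eta$, the main branch on $P$ does not drop, and its last model is an initial segment of the last model on $Q$.*

**Fact 3.4** (weak Dodd–Jensen lemma, Neeman–Steel; see [St1, §4]). *A countable mouse $P\models\mathsf{ZFC}^-$ has a strategy $\Gamma$ such that $P$ embeds elementarily neither into a proper segment of a countable $\Gamma$-iterate, nor into any segment of a countable dropping $\Gamma$-iterate.*

Two lemmas replace the countable completeness and the pointwise definability used in [S1].

**Lemma 3.5.** *Let $I$ be precipitous, $p\in I^+$, $\chi$ a large regular cardinal, and $\mathfrak A$ an expansion of $(H_\chi,\in,I,p)$ in a countable language. Then there are a countable transitive $M$, an elementary $\pi:M\to\mathfrak A$, and an $M$-generic $g\subseteq\pi^{-1}(I^+)$ containing $\pi^{-1}(p)$, such that $\pi$ factors elementarily through $\mathrm{Ult}(M,g)$.*

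*Proof.* We may assume that $\mathfrak A$ has Skolem functions. We seek a countable $X\prec\mathfrak A$ and $a\in p$ such that
$$\text{for each dense }\Delta\subseteq I^+\text{ in }X\text{ there is }A\in\Delta\cap X\text{ with }a\in A.\tag{2}$$
Given these, let $\pi$ be the uncollapse of $X$ and $g=\{A\in\pi^{-1}(I^+):a\in\pi(A)\}$. By (2), $a$ lies in no member of $I\cap X$, and $g$ is $M$-generic. The factor map is $[f]_g\mapsto\pi(f)(a)$.

Let $G\ni p$ be generic, with ultrapower $j:V\to U$. In $V[G]$ choose a countable $Y\prec\mathfrak A$ such that $G\cap\Delta\cap Y\neq\emptyset$ for each dense $\Delta\in Y$. Then $j[Y]\prec j(\mathfrak A)$ and $[\mathrm{id}]_G$ satisfy (2) for $j(I)$.

In $U$, form the tree of attempts to enumerate such a substructure, with a fixed bookkeeping of the entries which must be Skolem values or witnesses to (2). It is illfounded in $V[G]$, hence in $U$. Elementarity now gives $X$ and $a$. □(Lemma 3.5)

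Let $N$ be a mouse modelling ZFC, $\Omega=(\kappa^{++})^N$ and $R=N|\Omega$. Call an elementary $e:R\to P$ *small* if $P$ is transitive, $e(\kappa)<\Omega$, and each element of $P$ is $e(f)(a)$ for some $f\in R$ with domain $\kappa$ and some $a<e(\kappa)$.

**Lemma 3.6.** *Let $G$ be $N$-generic for a poset in $R$. If $e_0,e_1:R\to P$ are small embeddings in $N[G]$ into the same premouse, then $e_0=e_1$.*

*Proof.* A small $e$ is the ultrapower map of the extender $E=e\restriction\mathcal P(\kappa)^R$, which lies in $H_\Omega^{N[G]}=R[G]$. For $\beta<\Omega$, the functions $\kappa\to R|\beta$ in $R$ form an element of $R$. So the part of $\mathrm{Ult}(R,E)$ which they represent is an element of $R[G]$. Hence the following is first order over $(R[G],R)$, as a property of $x\in R$:

> There are extenders $E_0,E_1$ over $R$, on $\kappa$, whose ultrapowers are wellfounded and equal, and whose ultrapower maps differ at $x$.

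By the definability of forcing, the class of $x$ for which some condition in some poset of $R$ forces this is definable over $R$ without parameters. Suppose that it is nonempty, and let $x$ be its least element in the canonical wellorder of $R$. Then $x$ is definable in $R$. So any two elementary maps from $R$ into one premouse agree at $x$, contrary to the choice of $x$. □(Lemma 3.6)

**Theorem 3.7.** *Let $N$ be a tame mouse modelling ZFC, $\kappa$ an infinite cardinal of $N$, and $\delta=\delta_\kappa$. Suppose that $\delta$ is not measurable in $N$, and that either $\delta=\kappa$ or $N$ is self-iterable at $\kappa$. Then in $N$, every $\delta$-complete precipitous ideal on $\kappa$ is atomic.*

**Remark 3.8.** The proof of 3.5 is a known absoluteness argument; compare Schindler's theorem on ideals on $\omega_1$ in [CZ]. Lemma 3.6 is a local, generic form of Woodin's argument that definable embeddings into one model agree on the ordinals; see [Go, §3]. Boolean-valued comparison, used below, is also a known device. Self-iterability of tame mice is studied in [SS] and [S1, §5].

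*Proof of Theorem 3.7.* Let $I$ be such an ideal, $\Omega=(\kappa^{++})^N$ and $R=N|\Omega$. For generic $G\subseteq I^+$ let
$$j:R\to S=\mathrm{Ult}(R,G).$$
Since $N\models\mathsf{GCH}$, we have $I^+\in R$, $\Omega$ is regular in $N[G]$, and $o(S)=\Omega$. By $\delta$-completeness, $S|\delta=R|\delta$. It suffices to show that $G\in N$ for every $G$.

We compare $R$ with all possible values of $S$ at once, so that the tree on $R$ lies in $N$. The branches on $S$ will be found from the Q-structures on the side of $R$. In a hull given by 3.5 the ultrapower is truly iterable, and this will show that the branches exist.

**Claim 1.** *Let $P$ be a model of a normal tree on $R$, above $\delta$, whose extenders have length $>\delta$.*

(a) *If $\xi>\delta$ and $(P\|\xi,E)$ is an active tame premouse, then $\mathrm{crit}(E)\geq\delta$.*

(b) *Suppose that $\eta>\delta$, $P\|\eta$ has no largest cardinal, and the extenders on the branch to $P$ have length $<\eta$. Then $Q(P,\eta)$ exists. If the branch does not drop, it is a proper segment of $P$.*

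*The corresponding statements hold for any premouse elementarily equivalent to $R$.*

*Proof.* We have $P|\delta=R|\delta$ and $\mathcal P(\delta)^P\subseteq R$. So the Woodin cardinals $\leq\delta$ of $R$ are Woodin in $P\|\xi$, and (a) follows from tameness.

For (b), if the branch drops then $P$ projects below $\eta$. Otherwise its embedding fixes $\delta$, by 3.2 and because $\delta$ is not measurable. So $P$, like $R$, has a largest cardinal and no Woodin cardinal above $\delta$. Hence $\eta<o(P)$, and $\eta$ is not a Woodin cardinal of $P$. □(Claim 1)

Working in $N$, we build a padded normal tree $\mathcal T$ on $R$ with models $R_\alpha$, a name for a padded normal tree $\mathcal U$ on $S$ with models $S_\alpha$, and increasing ordinals $\xi_\alpha>\delta$.

Suppose that $R_\alpha$ and $\dot S_\alpha$ are given, with $\alpha<\Omega$. Let $\zeta_\alpha$ be the least among $o(R_\alpha)$ and the possible values of $o(\dot S_\alpha)$. Let $\xi_\alpha$ be the least $\xi\leq\zeta_\alpha$ such that some condition forces $R_\alpha|\xi\neq\dot S_\alpha|\xi$. If there is no such $\xi$, stop. Otherwise each tree uses the extender indexed at $\xi_\alpha$ in its current model, and pads if there is none. Thus
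$$\text{it is never forced by every condition that }E^{\mathcal T}_\alpha=E^{\mathcal U}_\alpha.\tag{3}$$
By Claim 1(a), both trees are above $\delta$.

Let $\lambda\leq\Omega$ be a limit and $\eta=\sup_{\alpha<\lambda}\xi_\alpha$. A tree which has stopped moving keeps its last model. If $\mathcal T$ moves cofinally in $\lambda$, it follows the strategy given by self-iterability. (When $\delta=\kappa$, Claim 3 shows that this never happens.) If $\mathcal U$ moves cofinally in $\lambda$, then $M(\mathcal U\restriction\lambda)=R_\lambda\|\eta$, so $Q(R_\lambda,\eta)$ exists by Claim 1(b). Then $\mathcal U$ takes the cofinal wellfounded branch $c$ with
$$Q(\mathcal U\restriction\lambda,c)=Q(R_\lambda,\eta).$$

**Claim 2.** *It is forced that the ultrapowers of $\mathcal U$ are wellfounded and that the required branches exist.*

*Proof.* Suppose that $\alpha$ is the first stage at which some $p$ forces a failure. Apply 3.5 in $N$, to $p$ and a large $N|\chi$, with constants for the construction so far. We obtain $\pi:M\to N|\chi$ and $g$. Bars denote preimages under $\pi$, with names evaluated by $g$.

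Both $\bar R$ and $\bar S=\mathrm{Ult}(\bar R,g)$ embed elementarily into $R$, so both are mice. In $V$, fix a strategy $\Lambda$ for $\bar S$ and a strategy $\Gamma$ for $\bar R$ as in 3.4.

First, $\bar{\mathcal T}$ is via $\Gamma$. At a limit where it moves cofinally, the Q-structure of its branch embeds by $\pi$ into a segment of a correct iterate of $R$, and so is iterable. The branch chosen by $\Gamma$ also has a Q-structure, by Claim 1(b). The two branches agree by 3.3(a) and (b).

Next we show inductively that $\bar{\mathcal U}$ is via $\Lambda$. Let $\lambda\leq\bar\alpha$ be a limit in which it moves cofinally. Put
$$c=\Lambda(\bar{\mathcal U}\restriction\lambda),\qquad\eta=\delta(\bar{\mathcal U}\restriction\lambda),\qquad Q=Q(\bar R_\lambda,\eta).$$
It suffices to see that $Q(\bar{\mathcal U}\restriction\lambda,c)=Q$. If the left side exists, this is 3.3(a).

Suppose that it does not exist. Then $c$ does not drop and $\eta$ is Woodin in $M_c$. Compare $M_c$ with $Q$, using $\Lambda$ and $\Gamma$. By 3.3(c), we get elementary maps
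$$\bar R\to\bar S\to M_c\to P',$$
where $P'$ is an initial segment of an iterate of $Q$ above $\eta$. Now $Q$ projects to $\eta$ or below, and either $Q$ is a proper segment of $\bar R_\lambda$ or the branch to $\bar R_\lambda$ drops. So $P'$ is a proper segment of a $\Gamma$-iterate of $\bar R$, or a segment of a dropping one. This contradicts 3.4.

If $\bar\alpha$ is a successor, the ultrapower at that stage is therefore wellfounded. If $\bar\alpha$ is a limit, we have just seen that $\Lambda$ gives a wellfounded branch with the required Q-structure, and this branch lies in $M[g]$ by 3.3(b). Either conclusion contradicts $\bar p\in g$. □(Claim 2)

**Claim 3.** *If $\delta=\kappa$, then $\mathcal T$ never moves.*

*Proof.* Suppose that it first moves at $\alpha$, and let $p$ force $R|\xi_\alpha\neq\dot S_\alpha|\xi_\alpha$. Take $M,g,\Gamma,\Lambda$ as above for this $p$. Then $\bar{\mathcal U}\restriction(\bar\alpha+1)$ is via $\Lambda$. Each extender it has used was indexed where $\bar R$ is passive. So, ignoring padding, it is an initial part of the comparison of $\bar S$ with $\bar R$ by least disagreement. At the next step, that comparison uses an extender of $\bar R$.

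Complete the comparison in $V$. It is above $\bar\kappa$ by Claim 1(a). Since $\bar R$ embeds into $\bar S$, 3.4 implies that the main branch on $\bar R$ does not drop. This branch is nontrivial, and its critical point is an inaccessible of $\bar R$ which is $\geq\bar\kappa$. So the critical point is $\bar\kappa$. By 3.2, $\bar\kappa$ is measurable in $\bar R$, contrary to the hypothesis on $\delta$. □(Claim 3)

Since $\Omega$ is regular in $N[G]$, the models of either tree before stage $\Omega$ are of two kinds. Those reached without a drop have height $\Omega$ and a largest cardinal. The others have height $<\Omega$ and are unsound. In particular, $\xi_\alpha<\Omega$.

**Claim 4.** *The construction stops before stage $\Omega$.*

*Proof.* Suppose not, and let $W=R_\Omega\|\Omega$. There are fewer than $\Omega$ conditions, so one of them forces that at least one tree moves cofinally in $\Omega$. The lengths of the extenders used are cardinals of $W$, so $W$ has no largest cardinal. But $W$ does not depend on $G$. Hence for every $G$, both trees move cofinally: otherwise $W$ would be one of the models just described.

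Let $b$ and $c$ be the branches of $\mathcal T$ and $\mathcal U$ at $\Omega$. In $N[G]$, apply the reflection argument from the proof of the comparison lemma [St1, §3]. That argument needs models of size $<\Omega$. Along a non-dropping branch, use the initial segments of the models at their largest cardinals. These have size $<\Omega$ and contain all the sets measured along the branch.

We get a club of $\mu\in b\cap c$ such that $i^{\mathcal T}_{\mu,\Omega}$ and $i^{\mathcal U}_{\mu,\Omega}$ have critical point $\mu$ and agree on $\mathcal P(\mu)^W$. For such $\mu$, the first extenders used after $\mu$ along $b$ and $c$ are compatible. Their lengths are cardinals of $W$, so they are equal by the initial segment condition. Having the same length, they are used at the same stage.

By the $\Omega$-chain condition, some $\mu$ is forced by every condition to lie in this club. The stage of the first extender after $\mu$ along $b$ does not depend on $G$. This contradicts (3). □(Claim 4)

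Let $\alpha$ be the last stage and $P=R_\alpha|\zeta_\alpha$. For every $G$ we have $P=S_\alpha|\zeta_\alpha$.

**Claim 5.** *For every $G$, $R_\alpha=P=S_\alpha$ and neither main branch drops.*

*Proof.* It suffices to show that $\zeta_\alpha=\Omega$. Otherwise, for some $G$, $P$ is the last model of one of the trees and is reached by a drop. So $P$ is unsound, and is not a proper segment of any premouse. Hence for every $G$, $R_\alpha=P=S_\alpha$ and both main branches drop.

On each side, the embedding after the last drop in model or degree is then the core embedding of $P$. So the first extenders applied there are compatible. As in Claim 4, they are equal and are used at the same stage. This holds for every $G$, contradicting (3). □(Claim 5)

Let $i:R\to P$ and $i':S\to P$ be the main branch embeddings. Each critical point along these branches is inaccessible in the current model, so is at most the current image of $\kappa$. It follows that $i$ and $i'\circ j$ are small. By 3.6, $i=i'\circ j$. With $a=i'([\mathrm{id}]_G)$, we get
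$$G=\{A\in\mathcal P(\kappa)^N:a\in i(A)\}.$$
Since $i\in N$, $G\in N$. □(Theorem 3.7)

**Corollary 3.9.** *Let $N$ be a tame mouse modelling ZFC. Then in $N$, a limit $\kappa$ of Woodin cardinals carries a $\kappa$-complete precipitous ideal iff it is measurable. If $N$ is self-iterable, then the least $\kappa$ carrying a nowhere prime $\kappa$-complete precipitous ideal is the least measurable limit of Woodin cardinals, and one exists iff the other does.*

*Proof.* An atom of a $\kappa$-complete ideal on $\kappa$ gives a measure on $\kappa$. So the first statement follows from the case $\delta=\kappa$ of 3.7.

A measurable Woodin cardinal is a limit of Woodin cardinals. So if there is no measurable limit of Woodin cardinals $\leq\kappa$, then $\delta_\kappa$ is not measurable, and 3.7 applies to $\kappa$. Together with 2.4(c), applied in $N$, this gives the second statement. □(Corollary 3.9)

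## 4 Ideals in Minimal Mice

In this section we apply the analysis to particular mice, whose existence and iterability we assume. These mice find their Q-structures by background constructions, as in [S1, §5].

**Fact 4.1** (Mitchell–Steel; see [MS, §§11–12] and [St2]). *Let $M\models\mathsf{ZFC}^-$ be a tame mouse, $\gamma$ a regular cardinal of $M$, $g$ generic for a poset in $M|\gamma$, and $C\in(M|\gamma)[g]$ a premouse. In $M[g]$, perform the maximal fully backgrounded construction over $C$, with backgrounds induced by extenders on the $M$-sequence with critical point $>\gamma$. Its models are iterable in $V$, as premice over $C$. Moreover:*

(a) *If $M$ is a proper class, then so is the output, and every Woodin cardinal of $M$ above $\gamma$ is Woodin in it.*

(b) *If $M$ has $\ell+1$ Woodin cardinals above $\gamma$, then the construction reaches $M_\ell^\#(C)$.*

**Theorem 4.2.** *Let $M^*$ be the least sound active mouse whose top critical point is a limit of Woodin cardinals. Let $N$ be the proper class model left by iterating its top measure out of the universe. Then $N$ has a proper class of weakly compact limits of Woodin cardinals. In $N$, for every $\kappa$, every $\kappa$-complete precipitous ideal on $\kappa$ is atomic.*

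*Proof.* The critical points of the iteration, which include all uncountable cardinals of $V$, are weakly compact limits of Woodin cardinals in $N$. By the minimality of $M^*$, the following holds when $P$ is $N$, or an iterate of an initial segment of $N$:
$$\text{for no }E\text{ on the }P\text{-sequence does }P|\mathrm{crit}(E)\text{ have unboundedly many Woodin cardinals.}\tag{4}$$
So $N$ is tame and has no measurable limit of Woodin cardinals. By 3.7, it suffices to show that $N$ is self-iterable at each $\kappa$.

Let $\Omega=(\kappa^{++})^N$, and let $\mathcal T\in N$ be a correct tree on $N|\Omega$, above $\delta_\kappa$, of limit length $\leq\Omega$. As in Claim 1(b), the correct branch has a Q-structure $Q$. Let $\eta=\delta(\mathcal T)$, and let $W$ be the output of the construction of 4.1 in $N$ over $M(\mathcal T)$.

Suppose that some level of $W$ defines a new bounded subset of $\eta$ or a counterexample to its Woodinness. Then the first such level is $Q$, by 3.3(a). By 3.3(b), $N$ contains the correct branch and identifies it uniformly in $\mathcal T$, as required.

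Suppose that there is no such level. Then $W$ can be regarded as an ordinary premouse in which $\eta$ is Woodin and not overlapped. Let $\theta>\Omega$ be regular in $V$. Then $W|\theta$ satisfies ZFC and has unboundedly many Woodin cardinals. Compare it with $Q$.

By 3.3(c), the last model on $Q$ has height $\geq\theta$. As $|Q|<\theta$, the tree on $Q$ moves cofinally in $\theta$, and the critical points along its branch at $\theta$ include a club. The branch at $\theta$ on the other side does not drop and maps $\theta$ into $\theta$, since otherwise the reflection argument would yield compatible extenders. So the common part of height $\theta$ is elementarily equivalent to $W|\theta$. Hence one of those critical points is a limit of Woodin cardinals of the common part. This contradicts (4). □(Theorem 4.2)

In $M_n$, the completeness hypothesis of 3.7 can be removed.

**Theorem 4.3.** *Let $1\leq n<\omega$. In $M_n$, every precipitous ideal, on any set, is atomic.*

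By [S1, Theorem 4.8], the corresponding generic ultrapowers are therefore finite normal iterates of $M_n$.

*Proof.* Let $N=M_n$ and suppose otherwise. Some restriction of a non-atomic ideal is nowhere prime. So let $\kappa$ be the least cardinal carrying a nowhere prime precipitous ideal $I$ in $N$. Define $\Omega,R,G$ and $j:R\to S$ as in the proof of 3.7.

Let $m$ be the number of Woodin cardinals $\leq\kappa$. $M_n$ is self-iterable (see the proof of [S1, Corollary 5.3]), so 3.7 shows that $m>0$. Thus $\delta=\delta_\kappa$ is Woodin.

Let $\varepsilon=\sup j[\delta]$, and let $S_0$ be the transitive collapse of
$$\{j(f)(b):f\in R,\ \mathrm{dom}(f)=\delta,\ b<\varepsilon\}\prec S.$$
We obtain elementary maps $j_0:R\to S_0$ and $k:S_0\to S$, with $j=k\circ j_0$ and $k\restriction\varepsilon=\mathrm{id}$. Since $\delta$ is regular in $R$, $j_0(\delta)=\varepsilon$. So $\varepsilon$ is the largest Woodin cardinal of $S_0$. Also $S_0|\varepsilon=S|\varepsilon$ and $o(S_0)=\Omega$.

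**Claim.** *In $N[G]$, $S_0$ and $S$ have a common non-dropping normal iterate $P$ of height $\Omega$.*

*Proof.* Compare them by least disagreement, with trees $\mathcal T$ on $S_0$ and $\mathcal U$ on $S$. Claim 1 of 3.7 applies to $S_0$, so both trees are above $\varepsilon$.

If $m=n$, then $S_0$ has no extenders indexed above $\varepsilon$, and $\mathcal T$ does not move. Otherwise let $\ell=n-m-1$. At a limit $\lambda\leq\Omega$ in which $\mathcal T$ moves cofinally, it takes the wellfounded branch whose Q-structure, viewed as a premouse over $C=M(\mathcal T\restriction\lambda)$, is a segment of $M_\ell^\#(C)$. Here $M_\ell^\#(C)$ is computed by the construction of 4.1(b). The branches of $\mathcal U$ are chosen from the Q-structures on the side of $S_0$, as before.

Suppose that some condition forces this process to break down, and take $M$ and $g$ as in Claim 2 of 3.7. Then $\bar S_0$ and $\bar S$ are mice. Let $\Gamma$ be a strategy for $\bar S_0$ as in 3.4.

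At a limit stage, the branch chosen by $\Gamma$ has a Q-structure $Q$, at some $\eta>\bar\varepsilon$. If $E$ is on the $Q$-sequence with $\mathrm{crit}(E)>\eta$, then $Q|\mathrm{crit}(E)$ has at least $m+1$ Woodin cardinals $\leq\eta$. Since $Q$ is $n$-small, it is $\ell$-small above $\eta$. So $Q$ is a segment of the true $M_\ell^\#(Q|\eta)$.

$M$ has $\ell+1$ Woodin cardinals above $\bar\Omega$, so $M[g]$ computes this mouse correctly, by 4.1(b). By 3.3, the branch chosen by $\Gamma$ lies in $M[g]$ and is the one prescribed. Hence $\bar{\mathcal T}$ is via $\Gamma$ and does not break down. The argument of Claim 2, with $\bar k:\bar S_0\to\bar S$ in place of $\bar R\to\bar S$, shows the same for $\bar{\mathcal U}$.

Finally, no extender is used on both sides at the same stage. So the arguments of Claims 4 and 5, applied to the single pair $(\mathcal T,\mathcal U)$, show that the comparison stops before $\Omega$, with a common last model and no drops. □(Claim)

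Let $i:S_0\to P$ and $i':S\to P$ be the iteration maps. Both $i\circ j_0$ and $i'\circ j$ are small, so they are equal by 3.6. Let
$$D=\{B\in\mathcal P(j_0(\kappa))^{S_0}:i'([\mathrm{id}]_G)\in i(B)\}.$$
Then $A\in G$ iff $j_0(A)\in D$. By 3.2, $D\in S_0$. So $D=j_0(F)(b)$ for some $F\in R$ with domain $\beta<\delta$ and some $b<j(\beta)$. Write $b=[h]_G$, where $h:\kappa\to\beta$.

For $A\subseteq\kappa$ in $N$, let $A^*=\{\zeta<\beta:A\in F(\zeta)\}$. Since $k(b)=b$,
$$A\in G\iff b\in j_0(A^*)\iff b\in j(A^*)\iff h^{-1}[A^*]\in G.$$
Let $p\in G$ force the equivalence of the first and last statements for all $A$. Then $A\cap p$ and $h^{-1}[A^*]\cap p$ are equal modulo $I$, for all $A$. Put
$$J=\{B\subseteq\beta:h^{-1}[B]\cap p\in I\}.$$
The map $B\mapsto h^{-1}[B]\cap p$ induces an isomorphism of $\mathcal P(\beta)/J$ with $\mathcal P(p)/I$, so $J$ is nowhere prime. Each generic ultrapower for $J$ embeds into the corresponding one for $I$, by $[f]\mapsto[f\circ h]$. So $J$ is precipitous. As $\beta<\delta\leq\kappa$, this contradicts the minimality of $\kappa$. □(Theorem 4.3)

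Theorems 2.5 and 4.3 leave open the case of a countable infinity of Woodin cardinals. There we do not know that $N[G]$ can find the Q-structures for trees on $S_0$.

**Question 4.4.** Is every precipitous ideal of $M_\omega$ atomic?
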